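\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.12in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Haus}{\mathcal H}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cur}[1]{\left[\!\left[#1\right]\!\right]}
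\newcommand{\eps}{\varepsilon}

\title[The Liouville theorem for minimal graphs]
{The Liouville Theorem for Minimal Graphs of Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Liouville theorem of Bombieri--De Giorgi--Miranda to the minimal
surface system, in every dimension and codimension and with no hypothesis on
the gradient. An entire solution whose components are bounded below is
constant. More generally, an entire solution is affine if one component has an
arbitrary linear lower bound and the others have linear lower bounds of
sufficiently small slope. Earlier results under one-sided bounds required
dimension two or a bound on the $2$-dilation.

The main estimate is an absolute mass bound under one-sided confinement. It
resembles the bound by which Jiang--Xie solved Lin's mass-bound problem, but it
does not use area minimality. We also obtain an interior gradient estimate, a
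half-space theorem, and a Harnack inequality for the system.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

\subsection{Background and motivation}

Let $n\ge2$ and $k\ge1$. We write points of $\R^{n+k}$ as
$z=(x,y)\in\R^n\times\R^k$ and put $\pi(z)=x$. Open balls in $\R^n$ and
$\R^{n+k}$ are denoted by $D_r$ and $B_r$, and are centered at the origin
unless a center is displayed. The graph of a smooth map
$u=(u^1,\dots,u^k)$ is minimal exactly when
\begin{equation}\label{eq:MSS}
 \partial_i\bigl(\sqrt{\det g}\,g^{ij}\partial_ju^\alpha\bigr)=0
 \quad(1\le\alpha\le k),
 \qquad g_{ij}=\delta_{ij}+\partial_iu\cdot\partial_ju.
\end{equation}
More generally, a \emph{minimal graph} over $\Omega\subset\R^n$ will mean a
locally Lipschitz map $u:\Omega\to\R^k$, or its graph $M$, such that $M$ with
multiplicity one is a stationary varifold in $\Omega\times\R^k$. It is
\emph{entire} if $\Omega=\R^n$.

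For $k=1$, Moser \cite{Moser} showed that entire solutions with bounded
gradient are affine. Bombieri, De Giorgi and Miranda \cite{BDM} proved an
interior gradient estimate that needs a bound for $u$ on one side only. It
follows that an entire solution with $u\ge-K|x|-c$ is affine, and that a
positive entire solution is constant. Some growth condition is necessary when
$n\ge8$ \cite{BDG}.

For systems the picture is different. Lawson and Osserman \cite{LO} found a
nonflat Lipschitz minimal cone that is a graph $\R^4\to\R^3$, so neither
Moser's theorem nor the gradient estimate extends as stated. They also showed
that minimal graphs need not be stable. Rigidity theorems for systems have
therefore usually restricted $Du$, as in the work of Hildebrandt, Jost and
Widman \cite{HJW}. Wang \cite{Wang} proved a gradient estimate, and a
Liouville theorem for positive solutions, when $u$ is area decreasing. Ding,
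Jost and Xin \cite{DJX} proved a Liouville theorem under the weaker assumption
that the $2$-dilation $|\Lambda^2Du|$ is bounded. For $n=2$ no such assumption
is needed, because the components of an entire solution are harmonic after a
linear change of variables \cite{Osserman}.

Other results replace conditions on $Du$ by two-sided bounds on the height.
Savin \cite{Savin} proved a regularity theorem for solutions uniformly close
to an affine map. Colding and Minicozzi \cite{CM} proved volume doubling for
stationary varifolds in a thin slab. Jiang and Xie \cite{JX} used this to
solve Lin's mass-bound problem for area-minimizing currents, and deduced a
Bernstein theorem for such currents of degree one and sublinear height. For
varifolds in an orthant, \cite{CM} gives a doubling inequality between regions
of different heights, but no absolute volume bound.

These works leave the following question unanswered for $n\ge3$ and $k\ge2$.

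\begin{problem}[Liouville problem for the minimal surface system]
\label{prob:Liouville}
Let $u:\R^n\to\R^k$ be an entire minimal graph with $u^\alpha>0$ for every
$\alpha$. Must $u$ be constant? More generally, does the one-sided theorem of
Bombieri--De Giorgi--Miranda extend to systems without a hypothesis on $Du$?
\end{problem}

\subsection{Statement of the results}

Our first theorem answers both questions. For $k=1$ it is the theorem of
\cite{BDM}.

\begin{theorem}\label{thm:Liouville}
For every $K\ge0$ there is $\delta=\delta(n,k,K)>0$ such that the following
holds. Let $u:\R^n\to\R^k$ be an entire minimal graph. Suppose that, for some
constant $c$ and all $x\in\R^n$,
\begin{equation}\label{eq:Liouville-hyp}
 u^\alpha(x)\ge-\delta|x|-c\quad(1\le\alpha\le k-1),
 \qquad
 u^k(x)\ge-K|x|-c.
\end{equation}
Then $u$ is affine. In particular, if every component of $u$ is bounded below,
then $u$ is constant.
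\end{theorem}

When $n\ge4$ and $k\ge3$, the Lawson--Osserman cone shows that $\delta$ cannot
be arbitrary. When $n\ge8$, the graph in \cite{BDG} shows that the condition
on $u^k$ cannot be omitted. The graph hypothesis matters as well, since the
catenoid lies in a slab for $n\ge3$.

We deduce Theorem~\ref{thm:Liouville} from a geometric statement. Call a
linear map $\lambda=(\lambda_1,\dots,\lambda_{k-1}):\R^{n+k}\to\R^{k-1}$
\emph{admissible} if its restriction to $\{0\}\times\R^k$ is onto. Then
$H=\ker\lambda$ has dimension $n+1$ and meets $\{0\}\times\R^k$ in a line. Fix
a unit vector $e$ on this line and put $w(z)=\langle z,e\rangle$. The model
case is $\lambda_\alpha=y_\alpha$ and $w=y_k$.

\begin{theorem}\label{thm:geometric}
Let $\lambda$ be admissible and $0<\kappa\le1/2$. There is
$\delta=\delta(n,\lambda,\kappa)>0$ such that the following holds. Let $M$ be
an entire minimal graph. Suppose that, along some sequence $R_i\to\infty$,
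\begin{align}
 M\cap B_{R_i}&\subset\{\lambda_\alpha\ge-\delta R_i,\ 1\le\alpha\le k-1\},
 \label{eq:geometric-confinement}\\
 M\cap B_{\kappa R_i}\bigl(-\tfrac12R_ie\bigr)&=\emptyset.
 \label{eq:geometric-gap}
\end{align}
Then $M$ is an affine $n$-plane.
\end{theorem}

The first obstacle is that no volume bound is given. A graph of codimension
one minimizes area and has Euclidean volume growth automatically. In higher
codimension even the holomorphic graph of $e^\zeta$, $\zeta\in\mathbb C$, does
not have Euclidean volume growth. The next theorem provides the missing bound.

For an $n$-plane $S$, let $J(S)$ be the Jacobian of $\pi|_S$. We say that an
$n$-varifold $V$ has \emph{at most $Q$ sheets} if
\begin{equation}\label{eq:sheets}
 \int\phi(\pi z)J(S)\,dV(z,S)\le Q\int_{\R^n}\phi\,dx
 \qquad\text{for all }0\le\phi\in C_c(\R^n).
\end{equation}
By the area formula, a graph has at most one sheet. Given an admissible
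$\lambda$, fix $\Lambda\ge1$ with
\begin{equation}\label{eq:Lambda}
 |\lambda(z)|\le\Lambda|z|,
 \qquad
 |z|\le\Lambda\bigl(|\pi z|+|\lambda(z)|+|w(z)|\bigr),
\end{equation}
and for $K\ge1$ set
\[
 Z_K=\{|x|<1,\ |\lambda|<1,\ |w|<K+1\}.
\]

\begin{theorem}\label{thm:mass}
There are $\eps=\eps(n,k,K\Lambda,\Lambda)\in(0,1/4)$ and
$C=C(n,K\Lambda)<\infty$ such that the following holds. Let $V$ be a
stationary $n$-varifold in $Z_K$ with at most $Q$ sheets, and assume
\begin{equation}\label{eq:mass-hyp}
 \supp V\subset\{w\ge-K\}\cap\{\lambda_\alpha\ge-\eps,\ 1\le\alpha\le k-1\}.
\end{equation}
Then
\begin{equation}\label{eq:mass-conclusion}
 \mu_V\bigl(Z_K\cap\{|x|<\tfrac14,\ |\lambda|<\eps,\ w<\tfrac14\}\bigr)\le CQ.
\end{equation}
\end{theorem}

No bound on $\mu_V(Z_K)$ is assumed. The proof rests on two inequalities. A
barrier adapted to the confinement bounds the weighted mass of all steep
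sheets by that of the remaining sheets; this inequality is homogeneous in $V$.
The projection bound \eqref{eq:sheets} then controls the remaining sheets by
$Q$.

The second obstacle comes from the large constant $K$. With
Theorem~\ref{thm:mass} we can pass to a limit varifold of codimension one in
$H$. The approximating graphs need not be stable, and the limit might a priori
contain vertical walls of higher multiplicity, attached to the rest along
junctions. We exclude these by a one-sided calibration inequality and a parity
argument, which together verify the hypotheses of Wickramasekera's regularity
theorem \cite{Wic}. The same analysis gives a local result.

\begin{theorem}\label{thm:gradient}
For every $K\ge1$ there are $\delta>0$ and $C<\infty$, depending only on $n$,
$k$ and $K$, such that the following holds. If $u:D_R\to\R^k$ is a minimal
graph and, on $D_R$,
\[
 |u^\alpha-u^\alpha(0)|\le\delta R\quad(1\le\alpha\le k-1),
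 \qquad
 u^k\ge u^k(0)-KR,
\]
then $u$ is smooth near $0$ and $|Du(0)|\le C$.
\end{theorem}

\begin{remark}\label{rem:credit}
Jiang and Xie \cite{JX} earlier closed a homogeneous confinement estimate with
a bound coming from the multiplicity of the projection.
Their second inequality is a squashing estimate, which needs area minimality.
Here we use \eqref{eq:sheets}, which counts sheets without sign.
Correcting a radial barrier by a convex function of the height is the device
of Colding and Minicozzi \cite{CM}, and a related use of barriers to control
area appears in White \cite{WhiteBlowup}. The paraboloid cutoffs in
Sections~\ref{sec:barrier} and~\ref{sec:slope} are modeled on Korevaar's proof
of the scalar gradient estimate \cite{Korevaar}.
\end{remark}

\begin{remark}\label{rem:limits}
The constants in Theorem~\ref{thm:mass} are explicit. The other values of
$\delta$ come from compactness. We do not determine whether two components may
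have arbitrary linear lower bounds, or whether a single positive component
must be constant when the others are unrestricted.
\end{remark}

Section~\ref{sec:preliminaries} records the results on varifolds that we
quote. In Section~\ref{sec:technical} we construct the barrier and analyze the
limits of codimension one. The four theorems above are proved in
Section~\ref{sec:proofs}. Section~\ref{sec:app} contains the half-space
theorem, the Harnack inequality, and a consequence for the special Lagrangian
equation.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Varifolds and cones}\label{sec:varifolds}

Our general reference is \cite{Simon}. We write $\mu_V$ for the weight of $V$,
$\supp V$ for its support, and $\Theta(V,z)$ for its density. For an $n$-plane
$S$ and a smooth function $f$, let $\nabla^Sf$ be the projection of $\nabla f$
to $S$, and let $\Delta_Sf=\tr_SD^2f$. The volume of $D_1$ is $\omega_n$.

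We use the monotonicity formula and the following theorems of Allard
\cite{Allard}. A sequence of stationary integral varifolds with locally
bounded mass has a subsequence converging to a stationary integral varifold
$V$, and the supports converge locally in the Hausdorff sense. If
$\Theta(V,z)=1$, then near $z$ both $V$ and all but finitely many members of
the subsequence are smooth submanifolds of multiplicity one, and the
convergence is smooth.

For an entire minimal graph $M$, put
\[
 \Theta_\infty(M)=\lim_{R\to\infty}
 \frac{\Haus^n(M\cap B_R)}{\omega_nR^n}\in[1,\infty].
\]
If $\Theta_\infty(M)<\infty$ and $r_i\to\infty$, a subsequence of $r_i^{-1}M$
converges to a stationary integral cone with density $\Theta_\infty(M)$ at the
origin. Allard's regularity theorem, applied in arbitrarily large balls, gives
$\eps_A=\eps_A(n,k)>0$ such that
\begin{equation}\label{eq:gap}
 \Theta_\infty(M)<1+\eps_A\quad\Longrightarrow\quad M\text{ is an affine plane}.
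\end{equation}
Condition \eqref{eq:sheets} is preserved by dilations and restrictions. It
also passes to varifold limits, because $J$ is continuous and nonnegative.

\begin{lemma}\label{lem:cone}
Let $C$ be a stationary integral cone with vertex $0$. If a linear function
$\ell$ is nonnegative on $\supp C$, then it vanishes on $\supp C$.
\end{lemma}

\begin{proof}
Use the field $\chi(|z|)\nabla\ell$, where $\chi$ is nonincreasing, constant
near $0$, and compactly supported. Since $z\in S$ for $C$-almost every
$(z,S)$, stationarity gives
\[
 \int\chi'(|z|)\,|z|^{-1}\ell(z)\,d\mu_C=0.
\]
The integrand has one sign and $\chi$ is arbitrary.
\end{proof}

\subsection{Parity and regularity}

Passing from currents to varifolds may lose multiplicity through cancellation.
The following special case of White's theorem says that the loss is even.

\begin{theorem}[White \cite{WhiteParity}]\label{thm:White}
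Let $T_j$ be locally integral $n$-currents without boundary in an open subset
of $\R^{n+k}$. Suppose that their associated varifolds are stationary and
converge to $V$. Then a subsequence of $T_j$ converges to a locally integral
current $T$ without boundary, and $V=V_T+2W$, where $V_T$ is the varifold of
$T$ and $W$ is an integral varifold.
\end{theorem}

For an integral $n$-varifold $V$ in an open subset of $\R^{n+1}$, let $\reg V$
be the set of points near which $\supp V$ is a smooth embedded hypersurface,
and let $\sing V=\supp V\setminus\reg V$. Fix an exponent $\sigma\in(0,1)$. A
point $z_0\in\sing V$ is a \emph{classical singularity} if, near $z_0$, the
support is a finite union of embedded $C^{1,\sigma}$
hypersurfaces-with-boundary that have a common $C^{1,\sigma}$ boundary
containing $z_0$ and are otherwise disjoint.

\begin{theorem}[Wickramasekera \cite{Wic}]\label{thm:Wic}
Let $V$ be a stationary integral $n$-varifold in an open subset of $\R^{n+1}$
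with no classical singularities. Suppose that
\begin{equation}\label{eq:stability}
 \mathcal Q(\zeta):=\int_{\reg V}\bigl(|\nabla\zeta|^2-|A|^2\zeta^2\bigr)\,d\Haus^n\ge0
 \qquad\text{for all }\zeta\in C_c^1(\reg V),
\end{equation}
where $A$ is the second fundamental form. Then $\sing V$ is empty if $n\le6$,
and has Hausdorff dimension at most $n-7$ if $n\ge7$.
\end{theorem}

\section{Technical Lemmas}\label{sec:technical}

\subsection{The one-sided barrier}\label{sec:barrier}

Fix an admissible $\lambda$ and $K\ge1$. Define
\begin{equation}\label{eq:constants}
\begin{gathered}
 \gamma=\frac1{16K\Lambda},\qquad
 a=\frac{\gamma^2}{k(2n+1)},\qquad
 L=\frac{2n+1}{\gamma^2},\\
 r_*=\frac{\gamma}{4\Lambda(2n+1)\sqrt k},\qquad
 \eps=r_*\exp(-1/a).
\end{gathered}
\end{equation}
Put $h_\alpha=\lambda_\alpha+2\eps$. Where all $h_\alpha$ are positive, let
\begin{equation}\label{eq:f}
 f=1-|x|^2-\frac{w+K}{2K}-a\sum_{\alpha=1}^{k-1}\log\frac{h_\alpha}{\eps}.
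\end{equation}
Let $\mathcal W$ be the set on the right of \eqref{eq:mass-hyp}. On
$\mathcal W$ every term subtracted in \eqref{eq:f} is nonnegative. Hence
$f\le1$ on $\mathcal W$, and
\begin{equation}\label{eq:positivity-set}
 |x|<1,\qquad -K\le w<K,\qquad \eps\le h_\alpha<r_*
 \qquad\text{on }\mathcal W\cap\{f>0\}.
\end{equation}
We call an $n$-plane \emph{steep} if it contains a unit vector $\xi$ with
$|\pi\xi|\le\gamma$. If $S$ is not steep, all singular values of $\pi|_S$
exceed $\gamma$, so
\begin{equation}\label{eq:Jacobian}
 J(S)\ge\gamma^n.
\end{equation}

\begin{lemma}[Barrier inequality]\label{lem:barrier}
At every point of $\mathcal W\cap\{f>0\}$,
\[
 \Delta_Sf+L|\nabla^Sf|^2\ge
 \begin{cases}
  1&\text{if $S$ is steep},\\
  -2n&\text{for every $n$-plane $S$}.
 \end{cases}
\]
\end{lemma}

\begin{proof}
The functions $w$ and $h_\alpha$ are affine, so
\begin{equation}\label{eq:trace-f}
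 \Delta_Sf\ge-2n+a\sum_\alpha\frac{|\nabla^S\lambda_\alpha|^2}{h_\alpha^2}.
\end{equation}
This proves the second bound. Now let $\xi\in S$ be a unit vector with
$|\pi\xi|\le\gamma$, and put
\[
 Y=\Bigl(\sum_\alpha\frac{\lambda_\alpha(\xi)^2}{h_\alpha^2}\Bigr)^{1/2}.
\]
By \eqref{eq:trace-f}, $\Delta_Sf\ge-2n+aY^2$. We may therefore assume
$aY^2<2n+1$, that is, $Y<(2n+1)\sqrt k/\gamma$. Then
\eqref{eq:positivity-set} gives $|\lambda(\xi)|\le r_*Y\le1/(4\Lambda)$. Since
also $|\pi\xi|\le1/(4\Lambda)$, it follows from \eqref{eq:Lambda} that
$|w(\xi)|\ge1/(2\Lambda)$. Consequently,
\[
 |\partial_\xi f|
 \ge\frac{|w(\xi)|}{2K}-2|x|\,|\pi\xi|-a\sqrt k\,Y
 \ge4\gamma-2\gamma-\gamma=\gamma.
\]
Thus $L|\nabla^Sf|^2\ge2n+1$, and the first bound follows from
\eqref{eq:trace-f}.
\end{proof}

\subsection{Limits of codimension one}\label{sec:limits}

The rest of this section proves the following proposition.

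\begin{proposition}\label{prop:limit}
Let $\lambda$ be admissible, let $K\ge1$ and $0<\rho<1$, and put
\[
 Z=\{|x|<\rho,\ |\lambda|<\rho,\ -K-1<w<\rho\}.
\]
Suppose that minimal graphs $M_j$ over $D_\rho$ converge as varifolds in $Z$
to $V$, and that
\begin{equation}\label{eq:limit-hyp}
 0\in\supp V\subset H\cap\{w\ge-K\}.
\end{equation}
Then, near $0$, $V$ is a smooth hypersurface of $H$ with multiplicity one, and
$\pi$ is injective on its tangent plane at $0$.
\end{proposition}

We keep these hypotheses until the end of the section. Let
$H_0=H\cap e^\perp$, and write points of $H$ as $(p,s)=p+se$ with $p\in H_0$.
Thus $s=w$. The map $\pi|_{H_0}$ is an isomorphism onto $\R^n$, and
\[
 U:=H\cap Z=D\times(-K-1,\rho),
 \qquad D=\{p\in H_0:|\pi p|<\rho\}.
\]
We regard $V$ as a stationary integral $n$-varifold in the convex open set
$U\subset H\cong\R^{n+1}$. Let $\mu$ be its weight, $\theta$ its multiplicity,
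and $\nu$ its unit normal in $H$, chosen so that $\langle\nu,e\rangle\le0$.
Set
\[
 v=|\langle\nu,e\rangle|.
\]

The Jacobian of $\pi$ on the tangent plane of $V$ is $v$ times the Jacobian of
$\pi|_{H_0}$. Since $V$ has at most one sheet, \eqref{eq:sheets} becomes
\[
 \int\phi(p)\,v\,d\mu\le\int_{H_0}\phi\,dp\qquad(\phi\ge0).
\]
By the area formula, the sum of the multiplicities of $V$ over almost every
$p\in D$ is at most one. Hence
\begin{equation}\label{eq:theta-one}
 \theta=1\quad\text{$\mu$-almost everywhere on }\{v>0\}.
\end{equation}
Moreover, there are a Borel set $G\subset D$ and a Borel function
$g:G\to[-K,\rho)$ such that
\begin{equation}\label{eq:area-formula}
 \int F\,v\,d\mu=\int_GF(p,g(p))\,dp
\end{equation}
for bounded Borel functions $F$ with compact support in $U$. Define
\begin{equation}\label{eq:E}
 E=\{(p,s)\in U:p\in G,\ s>g(p)\}.
\end{equation}

The next inequality comes from the classical calibration of a minimal graph.
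It is available only above the graph, but it controls the whole of $\mu$,
including any vertical part.

\begin{lemma}[One-sided calibration]\label{lem:calibration}
For every Lipschitz function $\phi$ with compact support in $U$,
\begin{equation}\label{eq:calibration}
 \int\phi\,d\mu\le\int_E|\nabla\phi|\,d\Haus^{n+1}.
\end{equation}
\end{lemma}

\begin{proof}
By mollification we may assume that $\phi$ is smooth. Put
\[
 \Phi(p,s)=\int_s^\rho\phi(p,t)\,dt,
 \qquad\text{so that}\qquad
 \nabla\Phi(p,s)=\int_s^\rho\nabla\phi(p,t)\,dt.
\]
Since $s\ge-K$ on $\supp V$, the support of $\Phi$ meets $\supp V$ in a
compact subset of $U$. We may therefore use $\Phi e$ in the first variation.
Its tangential divergence is
\[
 \langle\nabla\Phi,e\rangle-\langle\nabla\Phi,\nu\rangle\langle\nu,e\rangle
 =-\phi+\langle\nabla\Phi,\nu\rangle\,v.
\]
Stationarity and \eqref{eq:area-formula} give
\[
 \int\phi\,d\mu
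 =\int_G\int_{g(p)}^\rho\bigl\langle\nabla\phi(p,t),\nu(p,g(p))\bigr\rangle\,dt\,dp
 \le\int_E|\nabla\phi|.\qedhere
\]
\end{proof}

\begin{lemma}[Parity]\label{lem:parity}
The set $E$ has locally finite perimeter, and $|D\chi_E|\le\mu$. In
particular, $\chi_E$ is almost everywhere constant on each component of
$U\setminus\supp V$. Across a component of $\reg V$ it jumps if and only if
the multiplicity of that component is odd.
\end{lemma}

\begin{proof}
The oriented graphs $M_j$ have no boundary in $Z$. By
Theorem~\ref{thm:White}, there is a locally integral cycle $T$ in $U$ whose
absolute multiplicity $\theta_T$ satisfies
\begin{equation}\label{eq:parity}
 0\le\theta_T\le\theta,\qquad\theta_T\equiv\theta\pmod2
\end{equation}
almost everywhere. Since $T$ has codimension one in the convex set $U$, we can
write $T=\partial(b\cur U)$ with $b\in BV_{\rm loc}(U;\Z)$ and $|Db|=\|T\|$;
see \cite[Section~27]{Simon}. The function $b$ is constant on
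$D\times(-K-1,-K)$, and we normalize it to vanish there.

Slice $b$ by lines parallel to $e$, as in \cite[Section~3.11]{AFP}. For almost
every $p$, the integer-valued function $b(p,\cdot)$ jumps exactly at the
points of $T$ above $p$, and the jumps have size $\theta_T$. By
\eqref{eq:theta-one} and \eqref{eq:parity}, for almost every $p\in G$ there is
exactly one jump, of size one, at $s=g(p)$. For almost every $p\notin G$ there
is none. Thus $|b|=\chi_E$ almost everywhere, and so
$|D\chi_E|\le|Db|\le\mu$. Finally, $\chi_E\equiv b\pmod2$, and the last
assertion follows from \eqref{eq:parity}.
\end{proof}

From now on we modify $E$ on a null set so that it is a union of components of
$U\setminus\supp V$.

\subsection{Stability and the absence of junctions}\label{sec:stability}

Let $\Sigma$ be a component of $\reg V$. It is a minimal hypersurface, and its
multiplicity $\theta$ is constant. Near each point, $\Sigma$ has two sides.
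Let $N\in\{0,1,2\}$ be the number of these sides that lie in $E$. This number
is constant along $\Sigma$, whether or not $\Sigma$ is two-sided.

\begin{lemma}\label{lem:stability}
On every component of $\reg V$ we have $\theta=N\in\{1,2\}$. Moreover, the
stability inequality \eqref{eq:stability} holds.
\end{lemma}

\begin{proof}
Let $0\le\zeta\in C_c^\infty(\Sigma)$ be nonzero. Near $\supp\zeta$, let $d$
be the distance to $\Sigma$ and let $P$ be the nearest-point projection. For
small $t,\tau>0$, apply \eqref{eq:calibration} to
\[
 \phi_\tau=\min\bigl\{1,\ \tau^{-1}(t\,\zeta\circ P-d)_+\bigr\},
\]
extended by zero. Fix $t$ and let $\tau\downarrow0$. The left side tends to
$\theta\,\Haus^n(\{\zeta>0\})$. By the coarea formula, the right side is
\[
 \frac1\tau\int_0^\tau\Haus^n\bigl(E\cap\{t\,\zeta\circ P-d=c\}\bigr)\,dc.
\]
Locally, the set in this integral consists of $N$ normal graphs of height
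$t\zeta-c$ over $\{t\zeta>c\}$. In the limit we obtain the total area of the
$N$ normal graphs of height $t\zeta$ over $\{\zeta>0\}$. Expanding the area
element over the minimal hypersurface $\Sigma$, we find
\begin{equation}\label{eq:expansion}
 \theta\,\Haus^n(\{\zeta>0\})
 \le N\Bigl(\Haus^n(\{\zeta>0\})+\frac{t^2}{2}\mathcal Q(\zeta)\Bigr)+O(t^3).
\end{equation}
Letting $t\downarrow0$ gives $1\le\theta\le N\le2$. By
Lemma~\ref{lem:parity}, $\theta$ and $N$ have the same parity, so $\theta=N$.
Now \eqref{eq:expansion} gives $\mathcal Q(\zeta)\ge0$. This extends to all
$\zeta\in C^1_c(\reg V)$ by approximation, because
$\mathcal Q(|\zeta|)=\mathcal Q(\zeta)$.
\end{proof}

\begin{lemma}\label{lem:junction}
The varifold $V$ has no classical singularities.
\end{lemma}

\begin{proof}
Suppose that $z_0$ is a classical singularity, with sheets
$\Sigma_1,\dots,\Sigma_m$. By the constancy theorem and elliptic regularity,
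the interior of each $\Sigma_i$ lies in $\reg V$ and has constant multiplicity
$\theta_i$.

The tangent half-hyperplanes of the sheets at $z_0$ are distinct. Otherwise
two sheets would be graphs over the same $C^{1,\sigma}$ domain. Their
difference would have one sign, solve a linear divergence-form equation with
H\"older coefficients, and vanish to first order at a boundary point. This
contradicts the Hopf boundary lemma for such equations; see \cite{HS}.

Stationarity of the tangent cone excludes $m=1$. If $m=2$, it forces the two
half-hyperplanes to be opposite at every point of the common boundary. The
support is then a $C^1$ hypersurface, hence smooth, contrary to
$z_0\in\sing V$. Thus $m\ge3$.

The tangent cone at $z_0$ is the product of $\R^{n-1}$ with distinct rays
$\ell_1,\dots,\ell_m$ in a plane, carrying multiplicities $\theta_i$. The
blow-ups of $E$ converge in $L^1_{\rm loc}$ to $E_0\times\R^{n-1}$, where
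$E_0$ is a union of, say, $q$ of the $m$ sectors between consecutive rays. By
Lemma~\ref{lem:stability}, $\theta_i$ is the number of sectors of $E_0$
adjacent to $\ell_i$. Therefore
\[
 \sum_i\theta_i=2q,\qquad q\ge2.
\]
Since $m\ge3$, any two sectors have total angle less than $2\pi$. Hence some
sector of $E_0$ has angle $\vartheta<\pi$.

Inequality \eqref{eq:calibration} is scale invariant and passes to the
blow-up. Testing with a function on the plane times a slowly varying cutoff on
$\R^{n-1}$ gives
\begin{equation}\label{eq:planar}
 \sum_i\theta_i\int_{\ell_i}\phi\,d\Haus^1\le\int_{E_0}|\nabla\phi|\,d\Haus^2
\end{equation}
for all compactly supported Lipschitz functions $\phi$ on the plane. Let $F$
be the union of the initial unit segments of all the rays and the closed
triangle spanned by the two segments bounding the chosen sector. Take
$\phi=(1-\tau^{-1}\dist(\cdot,F))_+$ in \eqref{eq:planar}, and let
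$\tau\downarrow0$. The chosen sector contributes $2\sin(\vartheta/2)$ to the
right side, and every other sector of $E_0$ contributes $2$. Thus
\[
 2q\le2(q-1)+2\sin(\vartheta/2),
\]
which is false.
\end{proof}

Theorem~\ref{thm:Wic} now applies. In particular,
\begin{equation}\label{eq:small-singular-set}
 \Haus^{n-2}(\sing V)=0.
\end{equation}

\subsection{The slope bound}\label{sec:slope}

We first observe that $v$ is smooth on $\reg V$ and satisfies
\begin{equation}\label{eq:superharmonic}
 \Delta v=-|A|^2v\le0.
\end{equation}
On a component with $\theta=2$, \eqref{eq:theta-one} gives $v\equiv0$. A
component with $\theta=1$ has $E$ on exactly one side, so it carries the outer
unit normal $\nu_E$ of $E$. By \eqref{eq:E}, $\chi_E$ is nondecreasing in $s$.
Hence $v=-\langle\nu_E,e\rangle$ there, and this function is a Jacobi field.

\begin{lemma}\label{lem:slope}
There are $c_0>0$ and a ball $B\subset U$ centered at $0$ such that $v\ge c_0$
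on $B\cap\reg V$.
\end{lemma}

\begin{proof}
Choose $r>0$ with $\{p\in H_0:|p|\le r\}\subset D$, and put
\[
 \eta(p,s)=\frac\rho2-s-\beta|p|^2,
 \qquad\beta=\frac{K+\rho}{r^2}.
\]
The set $\mathcal K=\supp V\cap\{\eta\ge0\}$ is compact in $U$. On it we have
$|p|\le r$, $\eta\le K+\rho$, and $|\nabla\eta|\le1+2\beta r$. Since $s$ is
harmonic on $\reg V$, we have $\Delta\eta\ge-2n\beta$ there. Differentiating
$\eta$ along the tangential part $e-\langle e,\nu\rangle\nu$ of $e$ gives
\[
 |\nabla^S\eta|\ge1-v(1+2\beta r)\ge\frac12
 \qquad\text{wherever }v\le\tau_0:=\frac1{2(1+2\beta r)}.
\]
With $L_0=8n\beta+4$, it follows that
\begin{equation}\label{eq:strict}
 \Delta\exp(L_0\eta)>0
 \qquad\text{on }\mathcal K\cap\reg V\cap\{v\le\tau_0\}.
\end{equation}
Set $c_1=\tau_0\exp(-L_0(K+\rho))$ and define, on $\reg V$,
\[
 \zeta=\bigl(c_1(\exp(L_0\eta)-1)-v\bigr)_+.
\]
Where $\zeta>0$ we have $\eta>0$ and $v<\tau_0$. By \eqref{eq:superharmonic}
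and \eqref{eq:strict}, $\Delta\zeta>0$ on $\{\zeta>0\}$. Thus $\zeta$ is
bounded, locally Lipschitz, weakly subharmonic, and zero outside $\mathcal K$.

By \eqref{eq:small-singular-set} and the upper mass bounds from monotonicity,
the usual covering argument gives Lipschitz functions $0\le\psi_i\le1$ such
that $\psi_i=0$ near $\mathcal K\cap\sing V$, $\psi_i\to1$ on $\reg V$, and
$\int_{\mathcal K}|\nabla^S\psi_i|^2\,d\mu\to0$. Testing the subharmonicity of
$\zeta$ with $\psi_i^2\zeta$ yields
\[
 \int\psi_i^2|\nabla^S\zeta|^2\,d\mu
 \le4\int\zeta^2|\nabla^S\psi_i|^2\,d\mu\longrightarrow0.
\]
Hence $\zeta$ is locally constant on $\reg V$. Since $\Delta\zeta>0$ wherever
$\zeta>0$, we conclude that $\zeta\equiv0$. The lemma follows because
$\eta(0)>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
By Lemma~\ref{lem:slope} and \eqref{eq:small-singular-set}, $v\ge c_0$ holds
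$\mu$-almost everywhere in $B$. Therefore, in $B$,
\[
 \theta=1,\qquad\mu=|D\chi_E|,\qquad\langle\nu_E,e\rangle\le-c_0.
\]
It follows that the distributional derivative of $\chi_E$ in the direction
$e+p$ is nonnegative in $B$ for every $p\in H_0$ with $|p|\le c_0$. Since
$0\in\supp|D\chi_E|$, the set $E$ agrees near $0$, up to a null set, with the
epigraph of a Lipschitz function on $H_0$. The varifold $V$ is the graph of
this function with multiplicity one. The function is a Lipschitz weak solution
of the scalar minimal surface equation, so it is smooth by the De Giorgi--Nash
theorem and Schauder theory \cite{GT}. Its tangent plane at $0$ lies in $H$
and does not contain $e$. As $H\cap\ker\pi=\R e$, the map $\pi$ is injective
on this plane.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\subsection{The absolute mass bound}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
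Take $\eps$ from \eqref{eq:constants} and $f$ from \eqref{eq:f}. Let
$\chi:\R\to[0,1]$ be smooth and nondecreasing, with $\chi=0$ on
$(-\infty,1/8]$ and $\chi=1$ on $[1/4,\infty)$. Put
\[
 \Psi=\chi(f)\exp(Lf),\qquad X=\Psi\,\nabla f.
\]
The field $X$ is smooth near $\supp V$. On $\supp V\cap\{f\ge1/8\}$ we have
\[
 |x|^2\le\tfrac78,\qquad|w|\le K,\qquad|\lambda|\le\sqrt k\,r_*<\tfrac12,
\]
by \eqref{eq:f} and \eqref{eq:positivity-set}. This set is therefore compact
in $Z_K$. After multiplying $X$ by a cutoff equal to one near it, we may use
$X$ in the first variation.

Since $\chi'\ge0$,
\[
 \dv_SX\ge\Psi\bigl(\Delta_Sf+L|\nabla^Sf|^2\bigr).
\]
Stationarity and Lemma~\ref{lem:barrier} give the homogeneous inequality
\begin{equation}\label{eq:homogeneous}
 \int_{\{S\text{ steep}\}}\Psi\,dV\le2n\int_{\{S\text{ not steep}\}}\Psi\,dV.
\end{equation}
On the other hand, $\Psi\le\exp L$ on $\supp V$, so \eqref{eq:Jacobian} and
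\eqref{eq:sheets} imply
\begin{equation}\label{eq:inhomogeneous}
 \int_{\{S\text{ not steep}\}}\Psi\,dV
 \le\gamma^{-n}\exp(L)\int J(S)\,dV
 \le\gamma^{-n}\exp(L)\,\omega_nQ.
\end{equation}
Together these yield
\[
 \int\Psi\,d\mu_V\le(2n+1)\gamma^{-n}\exp(L)\,\omega_nQ.
\]
At a point of $\supp V$ in the region \eqref{eq:mass-conclusion} we have
$h_\alpha<3\eps$, and hence
\[
 f\ge1-\frac1{16}-\frac58-ak\log3\ge\frac14.
\]
Thus $\Psi\ge1$ there. This proves \eqref{eq:mass-conclusion}, with a constant
depending only on $n$ and $\gamma$.
\end{proof}

\subsection{The geometric rigidity theorem}

\begin{proof}[Proof of Theorem~\ref{thm:geometric}]
Put $K=3\Lambda/(2\kappa)$, so that $K\ge3\Lambda$. Let $\eps$ and $C$ be the
constants of Theorem~\ref{thm:mass}. If $z\in Z_K$, then
$|z-w(z)e|<2\Lambda$ by \eqref{eq:Lambda}. Consequently,
\[
 Z_K\subset B_{2K},
 \qquad
 Z_K\cap\{w<-K\}\subset B_{3\Lambda}(-Ke)=B_{2\kappa K}(-Ke).
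\]
Let $M$ satisfy \eqref{eq:geometric-confinement} and
\eqref{eq:geometric-gap}, and set $r_i=R_i/(2K)$. The two inclusions show that
\begin{equation}\label{eq:rescaled}
 (r_i^{-1}M)\cap Z_K\subset\{w\ge-K\}\cap
 \{\lambda_\alpha\ge-2K\delta,\ 1\le\alpha\le k-1\}.
\end{equation}
If $2K\delta\le\eps$, Theorem~\ref{thm:mass} applies with $Q=1$. The region in
\eqref{eq:mass-conclusion} contains $B_{\eps/\Lambda}$, so
\begin{equation}\label{eq:density-bound}
 \Theta_\infty(M)\le\frac{C\Lambda^n}{\omega_n\eps^n}.
\end{equation}
This bound is uniform as $\delta\downarrow0$.

Suppose that the theorem is false. Then there are nonplanar entire minimal
graphs $M_j$ satisfying its hypotheses with $\delta_j\downarrow0$. For large
$j$, \eqref{eq:density-bound} lets us choose a tangent cone $C_j$ of $M_j$ at
infinity along a subsequence of the corresponding radii $r_i$. The support of
$C_j$ satisfies \eqref{eq:rescaled} with $\delta=\delta_j$. After passing to a
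subsequence, the $C_j$ converge to a stationary integral cone $C_\infty$, and
\eqref{eq:gap} gives
\begin{equation}\label{eq:density-gap}
 \Theta(C_\infty,0)=\lim_{j\to\infty}\Theta_\infty(M_j)\ge1+\eps_A.
\end{equation}

On $\supp C_\infty\cap Z_K$ we have $w\ge-K$ and $\lambda_\alpha\ge0$. Since
$C_\infty$ is a cone, $\lambda_\alpha\ge0$ on its whole support, and
Lemma~\ref{lem:cone} gives $\supp C_\infty\subset H$. By a diagonal argument,
$C_\infty$ is the varifold limit of suitable dilations of the graphs $M_j$.
Proposition~\ref{prop:limit}, with $\rho=1/2$, now shows that
$\Theta(C_\infty,0)=1$. This contradicts \eqref{eq:density-gap}.
\end{proof}

\subsection{Solution of the Liouville problem}

We prove Theorem~\ref{thm:Liouville} for arbitrary linear forms, since this
version is needed in Section~\ref{sec:app}.

\begin{corollary}\label{cor:forms}
Let $\lambda_1,\dots,\lambda_k$ be linear forms on $\R^{n+k}$ whose
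restrictions to $\{0\}\times\R^k$ are linearly independent, and let $K\ge0$.
There is $\delta>0$, depending only on these data, such that an entire minimal
graph $M$ is an affine plane whenever, for some constant $c$,
\[
 \lambda_\alpha\ge-\delta|x|-c\quad(1\le\alpha\le k-1),
 \qquad\lambda_k\ge-K|x|-c
 \qquad\text{on }M.
\]
\end{corollary}

\begin{proof}
The map $\lambda=(\lambda_1,\dots,\lambda_{k-1})$ is admissible, and
$\lambda_k(e)\ne0$. Choose the sign of $e$ so that $\lambda_k(e)>0$, and then
choose $\kappa\in(0,1/2]$ with
\[
 \kappa\bigl(K+|\nabla\lambda_k|\bigr)<\tfrac12\lambda_k(e).
\]
On $B_{\kappa R}(-\frac12Re)$ we have $|x|<\kappa R$ and
$\lambda_k\le(\kappa|\nabla\lambda_k|-\frac12\lambda_k(e))R$. For large $R$,
this ball therefore misses $M$. Also $\lambda_\alpha\ge-2\delta R$ on
$M\cap B_R$ for $\alpha<k$ and large $R$. It remains to take $\delta$ to be
half the constant of Theorem~\ref{thm:geometric}.
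\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Liouville}]
Apply Corollary~\ref{cor:forms} with $\lambda_\alpha=y_\alpha$. The last
assertion follows because an affine function that is bounded below is
constant.
\end{proof}

\subsection{The interior gradient estimate}

\begin{proof}[Proof of Theorem~\ref{thm:gradient}]
We may assume $R=1$ and $u(0)=0$. Take $\lambda_\alpha=y_\alpha$, $w=y_k$ and
$\Lambda=1$. If the theorem fails, there are minimal graphs $u_j$ satisfying
its hypotheses with $\delta=1/j$, such that either $u_j$ is not smooth near
$0$ or $|Du_j(0)|>j$.

For large $j$, Theorem~\ref{thm:mass} bounds the area of the graph $M_j$ in
the set $Z$ of Proposition~\ref{prop:limit} with $\rho=\eps$. A subsequence
therefore converges in $Z$ to a varifold $V$, which satisfies
\eqref{eq:limit-hyp}. By that proposition and Allard's theorem, the $M_j$ are
smooth near $0$ for large $j$, and their tangent planes at $0$ converge to a
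plane on which $\pi$ is injective. Hence $u_j$ is smooth near $0$ and
$|Du_j(0)|$ is bounded, a contradiction.
\end{proof}

\section{Further applications}\label{sec:app}

We begin with a half-space theorem for graphs of arbitrary codimension.

\begin{theorem}\label{thm:half-space}
Let $u:\R^n\to\R^k$ be an entire minimal graph, and let $\ell:\R^n\to\R^k$ be
linear. If $u-\ell$ takes its values in a closed convex set that contains no
line, then $u-\ell$ is constant.
\end{theorem}

\begin{proof}
A closed convex subset of $\R^k$ containing no line lies in an intersection of
half-spaces $\{\langle b_\alpha,y\rangle\ge-c\}$, $1\le\alpha\le k$, with
linearly independent $b_\alpha$. Corollary~\ref{cor:forms}, applied with
$\lambda_\alpha(x,y)=\langle b_\alpha,y-\ell(x)\rangle$, shows that $u$ is
affine. The image of $u-\ell$ is then an affine subspace containing no line,
so it is a point.
\end{proof}

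The local counterpart of the Liouville theorem for positive solutions is a
Harnack inequality. Smallness is required at one point only.

\begin{theorem}\label{thm:Harnack}
There are $\delta>0$ and $C<\infty$, depending only on $n$ and $k$, such that
the following holds. Let $u:D_R\to\R^k$ be a minimal graph with
$u^\alpha\ge0$ for every $\alpha$ and $|u(0)|\le\delta R$. Then $u$ is smooth
in $D_{R/2}$, and
\[
 \sup_{D_{R/2}}u^\alpha\le C\inf_{D_{R/2}}u^\alpha\qquad(1\le\alpha\le k).
\]
\end{theorem}

\begin{proof}
We may take $R=1$. We first claim that there are $\delta_1,r_1\in(0,1)$ such
that $|u(0)|\le\delta_1$ implies that $u$ is smooth, with $|Du|\le1$, on
$D_{r_1}$.

Suppose that $u_j$ violates the claim for $\delta_1=r_1=1/j$. By
Theorem~\ref{thm:mass}, with $\lambda_\alpha=y_\alpha$, $w=y_k$ and $K=1$, a
subsequence of the graphs converges in a fixed ball about $0$ to a stationary
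integral varifold $V$. We have $0\in\supp V$, and $y_\alpha\ge0$ on $\supp V$
for all $\alpha\le k$. By Lemma~\ref{lem:cone} and the constancy theorem, any
tangent cone of $V$ at $0$ is a positive integer multiple of
$\R^n\times\{0\}$. It has at most one sheet, so its multiplicity is one.
Allard's theorem now shows that, for large $j$, $u_j$ is smooth with
$|Du_j|\le1$ on a fixed disk about $0$. This contradiction proves the claim.

Let $x_0\in D_{1/2}$ satisfy $|u(x_0)|\le\delta_1/2$. Applying the claim in
$D_{1/2}(x_0)$ shows that \eqref{eq:MSS} is a uniformly elliptic linear
equation for each $u^\alpha$ in $D_{r_1/2}(x_0)$. Moser's Harnack inequality
\cite{Moser} gives $C_1=C_1(n,k)\ge1$ with
\[
 C_1^{-1}u^\alpha(x_0)\le u^\alpha\le C_1u^\alpha(x_0)
 \qquad\text{on }D_{r_1/4}(x_0).
\]
Every point of $D_{1/2}$ can be reached from $0$ along a segment in
$N=\lceil2/r_1\rceil$ steps of length less than $r_1/4$. With
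$\delta=C_1^{-N}\delta_1/2$, the smallness condition holds at each step. The
theorem follows with $C=C_1^{2N}$.
\end{proof}

Finally, let $\varphi$ be a smooth solution of the special Lagrangian equation
\begin{equation}\label{eq:SL}
 \sum_{i=1}^n\arctan\mu_i(D^2\varphi)=\text{constant},
\end{equation}
where the $\mu_i$ are the eigenvalues. The graph of $D\varphi$ is minimal
\cite{HL}. Theorem~\ref{thm:Liouville} therefore gives a rigidity statement
with no restriction on the phase or on the Hessian.

\begin{corollary}\label{cor:SL}
For every $K\ge0$ there is $\delta=\delta(n,K)>0$ such that a smooth entire
solution of \eqref{eq:SL} is a polynomial of degree at most two whenever, for
some constant $c$,
\[
 \partial_i\varphi\ge-\delta|x|-c\quad(1\le i\le n-1),
 \qquad\partial_n\varphi\ge-K|x|-c.
\]
\end{corollary}

\end{document}
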